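\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper]{geometry}

\newcommand{\reals}{{\bf R}}
\newcommand{\complexes}{{\bf C}}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\newcommand{\adj}{\mathop{\rm adj}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title{Recovering all coefficients of an anisotropic elliptic system of
arbitrary order in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inverse boundary value problem in three dimensions for elliptic
equations and systems of order $2m$ whose principal part is unknown. We prove
that, near almost every homogeneous elliptic operator with constant
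coefficients, the Cauchy data determine all coefficients up to the natural
changes of variables. The coefficients are smooth but need not be analytic.
For linear elasticity no change of variables is left: near almost every
homogeneous medium, the displacement to traction map determines all 21
elastic moduli.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\reals^3$ be a bounded domain with smooth boundary. We
consider real $N\times N$ systems
\begin{equation}\label{e:Op}
L=\sum_{k=0}^{2m}A^{(k)}\cdot D^k,\qquad m\geq1,\quad N\geq1,
\end{equation}
with coefficients in $C^\infty(\bar\Omega)$. Every coefficient, including the
leading one, is to be recovered from the Cauchy data
\[
{\cal C}_L=\{(u,\partial_\nu u,\dots,\partial_\nu^{2m-1}u)|_{\partial\Omega}:
u\in C^\infty(\bar\Omega,\reals^N),\ Lu=0\}.
\]

Our operators will be close to a real homogeneous operator $L_0=\Gamma_0(D)$
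of order $2m$ with constant coefficients. Put $p_0=\det\Gamma_0$. We call
$L_0$ \emph{nondegenerate} if
\begin{enumerate}
\item[(i)] $p_0(\xi)\neq0$ for $\xi\in\reals^3\setminus\{0\}$,
\item[(ii)] $\nabla p_0(\zeta)\neq0$ for $\zeta\in\complexes^3\setminus\{0\}$,
\item[(iii)] there is no two-dimensional subspace of $\reals^3$ on which $p_0$
is divisible by the cube of a quadratic form or by the square of a quartic
form.
\end{enumerate}
Condition (i) is ellipticity. Conditions (ii) and (iii) hold outside a proper
algebraic set of symbols, by Lemma \ref{l:generic}. Our main result is the
following. Here $|L|_K$ is the sum of the $C^K$ norms of the coefficients of
$L$.

\begin{theorem}\label{t:Main}
Let $L_0$ be nondegenerate. There are $K$ and $\delta>0$, depending on $L_0$
and $\Omega$, with the following property. Let $L_1$, $L_2$ be as in
\eqref{e:Op} with $|L_j-L_0|_K\leq\delta$. Then ${\cal C}_{L_1}={\cal C}_{L_2}$
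if and only if
\[
L_2\big(M\,(u\circ F)\big)=M'\,\big((L_1u)\circ F\big),\qquad
u\in C^\infty(\bar\Omega,\reals^N),
\]
for a diffeomorphism $F$ of $\bar\Omega$ and smooth invertible matrix
functions $M$, $M'$ such that $F-\mathrm{id}$ and $M-I$ vanish on
$\partial\Omega$ with their derivatives of order less than $2m$.
\end{theorem}

The second result concerns elasticity. An elasticity tensor $C$ is a real
symmetric bilinear form on the symmetric $3\times3$ matrices, so it has 21
independent components. With $e(u)=(\nabla u+\nabla u^t)/2$, the equation of
equilibrium is $\mathop{\rm div}Ce(u)=0$. If $C$ is positive definite, the
displacement to traction map $\Lambda_C$ sends the boundary value of a
solution to $(Ce(u))\nu$. We call a constant tensor nondegenerate if its
operator is. Almost every positive definite tensor is nondegenerate, and this
remains true within the cubic class and within the orthotropic class (Lemma
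\ref{l:generic}).

\begin{theorem}\label{t:Elastic}
Let $C_0$ be a constant, positive definite, nondegenerate elasticity tensor.
There are $K$ and $\delta>0$, depending on $C_0$ and $\Omega$, such that the
following holds for all tensors $C_1,C_2\in C^\infty(\bar\Omega)$ with
$\|C_j-C_0\|_{C^K}\leq\delta$.
\begin{enumerate}
\item[(a)] If $\Lambda_{C_1}=\Lambda_{C_2}$, then $C_1=C_2$.
\item[(b)] The derivative of $C\mapsto\Lambda_C$ at $C_1$ is injective on
bounded measurable tensor fields.
\end{enumerate}
\end{theorem}

No material symmetry is imposed on $C_1$ or $C_2$. Neither is assumed to be
constant, and they are not assumed to agree at the boundary.

The table compares Theorem \ref{t:Main} with earlier results for operators of
order $2m\geq4$.

\begin{center}\small
\begin{tabular}{lll}
 & principal part & orders recovered\\
Brown, Faraco, Gauthier \cite{BFG} & $(-\Delta)^m$ & $k<m/2$, nonsmooth\\
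Bhattacharyya et al.\ \cite{BKS,BK} & $(-\Delta)^m$ & $k<m$ and part of $k=m$\\
Sahoo, Salo \cite{SS} & $(-\Delta)^m$ & $k<2m$, linearized problem\\
Theorem \ref{t:Main} & unknown, near $L_0$ & $k\leq2m$
\end{tabular}
\end{center}

Our theorems do not contain those results, and they have three limitations.
They are local in the space of coefficients, they need many derivatives, and
they exclude repeated characteristics. In particular $L_0$ cannot be
$(-\Delta)^m$ with $m\geq2$ or the isotropic Lam\'e operator, although it may
be arbitrarily close to either one.

Krupchyk, Lassas and Uhlmann \cite{KLU} recovered first order perturbations of
the polyharmonic operator, and Bhattacharyya and Ghosh \cite{BG} reached
second order. Our starting point is the paper of Brown, Faraco and Gauthier
\cite{BFG}. They motivate the problem by models from elasticity and ask how
far the restriction on the order of the unknown terms can be relaxed. In
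elasticity the material parameters are found in the principal part, which is
known in advance in all of these papers.

Unknown principal parts have mostly been studied for second order equations.
Sylvester and Uhlmann \cite{SU} treated isotropic conductivities. Results for
metrics that are nearly Euclidean, or nearly conformally Euclidean, are due to
Uhlmann and Wang \cite{UW}, Lin \cite{Lin}, and Mu\~noz-Thon and Stefanov
\cite{MS}. The preprint \cite{OA1} gives global uniqueness for smooth metrics,
and for Laplace--Beltrami operators it is much stronger than Theorem
\ref{t:Main}. For isotropic elasticity, uniqueness with a nearly constant
shear modulus is due to Nakamura and Uhlmann \cite{NU} and to Eskin and
Ralston \cite{ER}. Global results are in \cite{IY} for the plane and in
\cite{OA2} for three dimensions.

Much less is known for anisotropic elasticity. Nakamura, Tanuma and Uhlmann
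\cite{NTU} studied boundary determination for transversely isotropic media.
C\^arstea, Honda and Nakamura \cite{CHN} treated piecewise constant tensors.
Problems linearized at a constant tensor were considered by Ikehata \cite{Ik}
for plates and by Yang and Zhai \cite{YZ} for transversely isotropic
perturbations. We know of no earlier uniqueness theorem for the static problem
in three dimensions that covers an open set of smooth tensors.

The usual tool, complex geometrical optics solutions, needs Carleman estimates
for two opposite weights. A variable principal part requires both weights to
be convexified, and this costs an exponentially large factor. We avoid the
loss by treating the two equations together, one in $x$ and the other in $y$.
Near the diagonal $x=y$ the two operators almost agree, so their difference
needs very little convexity. Equality of the boundary data lets us write the
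difference of the coefficients as $L_2S-S'L_1$, where $S$ and $S'$ have
compactly supported kernels. We move these kernels to within distance $r$ of
the diagonal at the cost of a power of $r$. Taylor's formula then replaces $S$
and $S'$ by differential operators, and algebra reduces them to a change of
variables.

For constant coefficients, this reduction of supports belongs to the theory of
Ehrenpreis \cite{Eh}. Our weighted argument is modeled on the $L^2$ method for
$\bar\partial$ of H\"ormander \cite{H65} and of Andreotti and Vesentini
\cite{AV}. Continuation of kernels in two variables was used for analytic
metrics by Lassas, Taylor and Uhlmann \cite{LTU}. The algebraic step follows
the pattern of the classification of higher symmetries \cite{Ea}.

Section \ref{s:notation} fixes notation and describes the directions in which
we will work. Section \ref{s:shrink} contains the main analytic result, which
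moves supports toward the diagonal. In section \ref{s:maineqn} we derive an
equation for the difference of the coefficients, and in section \ref{s:uniq}
we deduce both theorems from it. Two algebraic lemmas are proved in Appendix
\ref{s:algebra}.

We write $a\lesssim b$ for $a\leq Cb$. The constant may depend on $L_0$ and
$\Omega$. It never depends on the scale $r$ or on the semiclassical parameter
$h$.

\section{Notation}\label{s:notation}

We put $D=-i\nabla$ and $A^{(k)}\cdot D^k=\sum_{|\alpha|=k}A_\alpha D^\alpha$.
An operator is real if it preserves real functions. The pairing
$\langle\cdot,\cdot\rangle$ is bilinear and $L^t$ is the corresponding
transpose. We denote the principal symbol of $L$ by $\Gamma(x,\zeta)$ and put
$p=\det\Gamma$. This is a real form in $\zeta$ of even degree $n=2mN$. Let
$L^\sharp$ be the operator whose symbol is the adjugate matrix $\adj\Gamma$.
Then $L^\sharp L$ and $LL^\sharp$ have the scalar principal symbol $pI$.

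A nondegenerate $L_0$ is fixed throughout. We say that $L$ is \emph{close} to
$L_0$ if $|L-L_0|_K\leq\delta$. We will increase $K$ and decrease $\delta$
finitely many times. This only shrinks the class of operators, so constants
that have already been found remain valid.

We use two standard facts. First, let $H_0$ be a homogeneous operator of order
$l$ with constant coefficients whose symbol is injective at each real
$\xi\neq0$, and let $s\in\reals$. If $H$ is close to $H_0$, then
\begin{equation}\label{e:ell}
\|v\|_{H^{s+l}}\lesssim\|Hv\|_{H^s},\qquad
v\in H^{s+l}(\reals^3),\quad\supp v\subset\{|x|\leq1\}.
\end{equation}
For $H_0$, the Fourier transform gives this with an additional lower order
norm. Compactness removes that norm, since $H_0$ annihilates no compactly
supported distribution. The perturbation is then absorbed.

Second, let $B=B(0,3)$ and $s\geq0$. Extension followed by convolution with a
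fundamental solution gives a real right inverse
$G_0:H^s(B)\to H^{s+2m}(B)$ of $L_0$. If $L$ is close to $L_0$, then
$G_0(LG_0)^{-1}$ is a bounded right inverse of $L$.

A real vector $\nu\neq0$ is \emph{simple} for a real elliptic form $p$ if $p$
has no repeated factor on any real plane through the origin which contains
$\nu$. This is an open condition on $(p,\nu)$. We need Calder\'on's uniqueness
theorem in the following form.

\begin{theorem}\label{t:Cal}
Let $P$ be a system with smooth coefficients and principal symbol
$p(x,\zeta)I$, where $p$ is real and elliptic. Suppose that $Pv=0$ near
$x_0\in\supp v$ and that the restriction of a smooth real function $\phi$ to
$\supp v$ has a local maximum at $x_0$. Then $\nabla\phi(x_0)$ is not simple
for $p(x_0,\cdot)$.
\end{theorem}

See \cite{Ca} or \cite[Sections 28.1--28.3]{H4}. The Carleman estimate for
$p(x,D)$ proved there absorbs all derivatives of lower order, so it may be
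applied to each component of $v$.

By (ii), $\{p_0=0\}$ is a nonsingular curve in the complex projective plane.
Hence $p_0$ is irreducible. Let ${\cal E}$ be the set of points of the curve
that are flexes or share their tangent line with another point of the curve.
This set is finite, and the Hessian $p_0''$ is invertible at every point of
the curve which is not a flex \cite{Fi}. For $[\zeta]\in{\cal E}$, condition
(i) shows that $\Pi_\zeta=\{\im(c\zeta):c\in\complexes\}$ is a plane in
$\reals^3$. We call a real vector \emph{regular} if it is nonzero and lies in
none of these planes.

\begin{lemma}\label{l:dir}
(a) Let $p_0(\zeta)=0$ with $\im\zeta$ regular. Then $\nabla p_0(\zeta)$ and
$p_0''(\zeta)e$ are linearly independent for every real $e\neq0$. If
$\zeta'\neq\zeta$ is a zero of $p_0$ with $\im\zeta'=\im\zeta$, then
$\nabla p_0(\zeta)$ and $\nabla p_0(\zeta')$ are linearly independent.

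(b) There are finitely many real unit vectors $n_a(p)$, depending smoothly on
the real form $p$ near $p_0$, such that every vector which is not simple for
$p$ is orthogonal to some $n_a(p)$. The planes $n_a(p_0)^\perp$ are distinct
and contain no regular vector.
\end{lemma}

\begin{proof}
(a) We have $[\zeta]\notin{\cal E}$, so $p_0''(\zeta)$ is invertible. Also
$p_0''(\zeta)\zeta=(n-1)\nabla p_0(\zeta)$, and $\zeta$ and $e$ are
independent by (i). This gives the first claim. If $\zeta'$ were a multiple of
$\zeta$, then $\zeta'-\zeta$ would be a real zero of $p_0$. Thus
$[\zeta']\neq[\zeta]$, and the two tangent lines differ.

(b) Suppose that $p_0$ has a repeated factor on a real plane $\Pi$. The
corresponding projective line is tangent to the curve at two conjugate points
$[\zeta]\neq[\bar\zeta]$. Hence $[\zeta]\in{\cal E}$ and $\Pi=\Pi_\zeta$, so
there are finitely many such planes. By compactness, a form $p$ near $p_0$ can
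have a repeated factor only on planes near these.

Choose coordinates with $\Pi=\{\xi_3=0\}$, and describe the nearby planes by
$\xi_3=b_1\xi_1+b_2\xi_2$ with $b\in\reals^2$. Put
$\Phi(w,b,p)=p(w,1,b_1w+b_2)$. By (i) and (iii), the multiple roots of
$\Phi(\cdot,0,p_0)$ are one pair of double roots $w_0\neq\bar w_0$. Since
$\Phi$ is real, it has a multiple root for $(b,p)$ near $(0,p_0)$ exactly when
its value at its unique critical point near $w_0$ is zero. The derivative of
this value with respect to $b$ at $(0,p_0)$ is
\[
b\mapsto\partial_3p_0(w_0,1,0)\,(b_1w_0+b_2).
\]
At $(w_0,1,0)$ we have $\partial_1p_0=0$, and $\partial_2p_0=0$ by Euler's
identity, so $\partial_3p_0\neq0$. As $w_0$ is not real, the derivative is an
isomorphism from $\reals^2$ to $\complexes$. The implicit function theorem
gives exactly one plane near $\Pi$, and it depends smoothly on $p$.
\end{proof}

\section{Moving supports toward the diagonal}\label{s:shrink}

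In this section, distributions on $\reals^3_x\times\reals^3_y$ take values in
$\complexes^N\otimes\complexes^N$. We consider two operators of order $n$ with
smooth coefficients. The operator $P_2$ acts in $x$ and on the first factor,
while $P_1$ acts in $y$ and on the second factor. Thus $P_1P_2=P_2P_1$. Their
principal symbols are $p_2(x,\zeta)I$ and $p_1(y,\zeta)I$, with $p_1$ and
$p_2$ real.

\begin{proposition}\label{p:shrink}
Given $s\geq0$, there are positive constants $r_0$, $\delta_0$, $R$ and
integers $K$, $\gamma$ for which the following holds. Let $0<r\leq r_0$ and
suppose that
\begin{equation}\label{e:near}
|P_j-p_0(D)I|_K\leq\delta_0\quad(j=1,2),\qquad |p_1-p_2|_K\leq\delta_0r.
\end{equation}
Let $g_1,g_2\in H^{-s}(\reals^6)$ be supported in $\{|x|,|y|\leq r_0\}$, and
assume that $P_1g_2-P_2g_1$ is supported in $\{x=y\}$. Then there is a
compactly supported $W$ with support in $\{|x|\leq1\}$ such that
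\[
\supp(g_j-P_jW)\subset\{|x-y|\leq2Rr\},\qquad
\|W\|_{H^{n-s}}\lesssim r^{-\gamma}(\|g_1\|_{H^{-s}}+\|g_2\|_{H^{-s}}).
\]
\end{proposition}

We will halve the distance to the diagonal repeatedly, losing a fixed factor
in the norm each time.

\subsection{Rescaling and the choice of weights}

Introduce coordinates $(x,z)$ by $y=x+rz$, with dual variables $(\xi,\eta)$.
Put
\[
Q_1=r^nP_1,\qquad Q_2=r^{n-1}(P_2-P_1).
\]
These operators commute. Since $n$ is even, their principal symbols are
\[
q_1=p_1(x+rz,\eta),\qquad
q_2=r^{-1}\big(p_2(x,\eta-r\xi)-p_1(x+rz,\eta)\big).
\]
For a distribution $W$ and a pair $f=(f_1,f_2)$ we write
\[
dW=(Q_1W,Q_2W),\qquad df=Q_1f_2-Q_2f_1,
\]
so that $d(dW)=0$. A pair $(g_1,g_2)$ corresponds to
\begin{equation}\label{e:fg}
f=(r^ng_1,\ r^{n-1}(g_2-g_1)).
\end{equation}
Then $df=r^{2n-1}(P_1g_2-P_2g_1)$, and $(P_1W,P_2W)$ corresponds to $dW$.

Choose four regular unit vectors $\kappa_1,\dots,\kappa_4$ with the origin in
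the interior of their convex hull. After a small perturbation, none of the
segments $[\kappa_i,\kappa_j]$ meets a line
$n_a(p_0)^\perp\cap n_{a'}(p_0)^\perp$ with $a\neq a'$. Choose also a unit
vector $\omega$ with $\omega\cdot n_a(p_0)\neq0$ for all $a$. Our weights are
built from
\[
\psi=\beta(|x|^2+|z|^2),\qquad
\ell_j=\kappa_j\cdot z+\omega\cdot x+\psi,
\]
where $\beta>0$ is small.

Fix $R\geq5$ with $\max_j\kappa_j\cdot z\geq5|z|/R$, and put $\rho=2R+2$. The
set
\[
{\cal K}=\{|x|\leq1,\ \ell_j\leq\rho\mbox{ for all }j\}
\]
lies in $\{|z|\leq R\rho\}$. We require $\psi\leq1/4$ when $|x|\leq1$ and
$|z|\leq R\rho$. Then
\begin{equation}\label{e:sets}
\{|x|\leq1,\ |z|\leq2R\}\subset{\cal K},\qquad
\{|x|\leq1,\ \ell_j\leq4\mbox{ for all }j\}\subset\{|z|\leq R\}.
\end{equation}
We work in the balls $U=\{\psi<\rho+2\}$ and $U'=\{\psi<\rho+3\}$, on which
$|\nabla\psi|\lesssim\sqrt\beta$. Thus we may fix $\beta$ so small that the
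following hold on $\bar U'$ for some $c>0$.
\begin{enumerate}
\item[(W1)] The vector $\nabla_z(\ell_j+\sigma\psi)$ is regular for
$0\leq\sigma\leq1$.
\item[(W2)] Every convex combination $(\omega',\kappa')$ of two of the vectors
$\nabla_{x,z}\ell_j$ satisfies $|\kappa'|\geq c$, $|\omega'\cdot n_a(p_0)|\geq c$,
and $|\kappa'\cdot n_a(p_0)|+|\kappa'\cdot n_{a'}(p_0)|\geq c$ for $a\neq a'$.
\end{enumerate}
The constants $r_0$ and $\delta_0$ will be chosen after $\beta$.

\subsection{A subelliptic estimate}

Let
\[
\mu=(1+r^2|\xi|^2+|\eta|^2)^{1/2},\qquad
\lambda=\langle\xi\rangle/\langle r\xi\rangle,
\]
where $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. We have $1\leq\lambda\leq1/r$ and
$\langle\xi\rangle\leq\lambda\mu$. Uniformly in $r$, these are order functions
whose derivatives are bounded by constant multiples of themselves. We use the
semiclassical calculus for such order functions \cite[Chapter 4]{Zw}. Each
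estimate that we take from it involves finitely many derivatives of the
symbols, and this determines $K$.

For $0<h\leq1$, let $Y_0$, $Y_1$, $Y_2$ be the Fourier multipliers obtained by
substituting $hD$ for $(\xi,\eta)$ in
\[
\mu^{n-s},\qquad\mathop{\rm diag}(\mu^{-s},\mu^{-s}\lambda^{-1}),\qquad
\mu^{-s-n}\lambda^{-1}.
\]
We measure the three kinds of objects by
\[
\|W\|_{(h)}=\|Y_0W\|,\qquad\|f\|_{(h)}=\|Y_1f\|,\qquad\|df\|_{(h)}=\|Y_2df\|,
\]
where a norm without a subscript is the norm in $L^2(dx\,dz)$. Up to fixed
powers of $h$, these norms are equivalent to those with $h=1$. Multiplication
by a smooth function is bounded in each of them by finitely many of its
derivatives. All of this is uniform in $r$.

Fix $j$ and $\sigma\in[0,1]$, and put $\varphi=\ell_j+\sigma\psi$ and
\[
\vartheta=\xi+i\nabla_x\varphi,\qquad\zeta=\eta+i\nabla_z\varphi,\qquad
\zeta'=\zeta-r\vartheta.
\]
On $\bar U'$ we define
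\[
a_1=\frac{p_1(x+rz,\zeta)}{\mu^n},\qquad
a_2=\frac{p_2(x,\zeta')-p_1(x+rz,\zeta)}{r\lambda\mu^n}.
\]
Let $a_1^0$, $a_2^0$ be the same expressions with $p_0$ in place of $p_1$ and
$p_2$. The numerator of $a_2$ is
\[
\big(p_2(x,\zeta')-p_2(x,\zeta)\big)+\big(p_2(x,\zeta)-p_1(x+rz,\zeta)\big).
\]
The first term is $O(r|\vartheta|\mu^{n-1})=O(r\lambda\mu^n)$, and the second
is $O(\delta_0r\mu^n)$ by \eqref{e:near}. Derivatives are treated in the same
way. Hence $a_k$ and its derivatives are bounded, and $a_k-a_k^0$ and its
derivatives are $O(\delta_0)$, uniformly in $r$.

Extend $a_k$ by a cutoff which is one on $\bar U'$, and let $T_k$ be its
semiclassical quantization. Put $d_\varphi=h^ne^{\varphi/h}de^{-\varphi/h}$.
For $\chi\in C_c^\infty(U')$ the calculus gives, in operator norm on $L^2$,
\begin{equation}\label{e:calc}
Y_1d_\varphi\chi Y_0^{-1}=\binom{T_1}{T_2}\chi+O(h),\qquad
Y_2\chi d_\varphi Y_1^{-1}=(-T_2,\ T_1)\chi+O(h).
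\end{equation}
The lower order terms of $P_k$ belong to the errors. Indeed, they carry a
factor $r$ in $r^nP_k$, so they are bounded uniformly in $Q_2$. In the same
way, $\|dW\|_{(1)}\lesssim\|W\|_{(1)}$ and $\|df\|_{(1)}\lesssim\|f\|_{(1)}$
when $W$ and $f$ are supported in $\bar U$.

\begin{lemma}\label{l:levi}
If $r_0$ and $\delta_0$ are small, there are $c,C_1>0$ such that
\[
C_1(|a_1|^2+|a_2|^2)|v|^2+\frac1i\{\bar a_v,a_v\}\geq c|v|^2,\qquad
a_v=v_1a_1+v_2a_2,
\]
for all $v\in\complexes^2$, $(x,z)\in\bar U'$ and $(\xi,\eta)\in\reals^6$.
\end{lemma}

\begin{proof}
It is enough to prove this for $a^0=(a_1^0,a_2^0)$, since $\delta_0$ may be
chosen afterwards. Consider the bounded vectors in $\complexes^6$
\[
b_1=\mu^{-n}\big(0,\nabla p_0(\zeta)\big),\qquad
b_2=\mu^{-n}\lambda^{-1}\Big(-\nabla p_0(\zeta'),\
\frac{\nabla p_0(\zeta')-\nabla p_0(\zeta)}r\Big).
\]
The Hessian of $\varphi$ is $2\beta(1+\sigma)I$. Therefore
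$\nabla_{x,z}a_k^0=2i\beta(1+\sigma)b_k$ and
$\nabla_{\xi,\eta}a_k^0=b_k+O(|a_k^0|)$, which gives
\[
\frac1i\{\bar a_v^0,a_v^0\}
=4\beta(1+\sigma)|v_1b_1+v_2b_2|^2+O(|a^0||v|^2).
\]
The lemma will follow, with $C_1$ large, if $|a^0|+|v_1b_1+v_2b_2|$ is bounded
below for $|v|=1$ and small $r$.

If this fails, there is a sequence with $r\to0$ along which $a^0\to0$ and
$v_1b_1+v_2b_2\to0$. Since $r\lambda\leq1$, both $p_0(\zeta)$ and
$p_0(\zeta')$ are $o(\mu^n)$. By ellipticity, $\mu$ is bounded. Passing to a
subsequence, $\zeta$ and $\zeta'$ converge to zeros $\zeta_0$ and $\zeta_0'$
of $p_0$. They have the same imaginary part, which is regular by (W1). There
are three cases, again after passing to a subsequence.

If $\zeta_0\neq\zeta_0'$, then $r\lambda$ has a positive limit. The second
components of $b_1$ and $b_2$ tend to nonzero multiples of
$\nabla p_0(\zeta_0)$ and $\nabla p_0(\zeta_0')-\nabla p_0(\zeta_0)$.

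If $\zeta_0=\zeta_0'$ and $\xi$ is bounded, then the first component of $b_2$
has a nonzero limit, while that of $b_1$ is zero.

If $\zeta_0=\zeta_0'$ and $|\xi|\to\infty$, then $r\xi\to0$ and
$\vartheta/\lambda$ tends to a real unit vector $e$. The second components
tend to nonzero multiples of $\nabla p_0(\zeta_0)$ and $p_0''(\zeta_0)e$.

By (ii) and Lemma \ref{l:dir}(a), the limits of $b_1$ and $b_2$ are linearly
independent in every case. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:sub}
Let $w$, $u_1$, $u_2\in L^2$ be supported in a fixed compact subset of $U'$.
For small $h$, uniformly in $r$ and $\sigma$,
\begin{align}
h^{1/2}\|w\|&\lesssim\|T_1w\|+\|T_2w\|,\label{e:sub0}\\
h^{1/2}\|u\|&\lesssim\|T_1^*u_1+T_2^*u_2\|+\|T_1u_2-T_2u_1\|.\label{e:sub1}
\end{align}
\end{lemma}

\begin{proof}
Put $v=(u_2,-u_1)$. Expanding the squares gives the identity
\[
\|T_1^*u_1+T_2^*u_2\|^2+\|T_1u_2-T_2u_1\|^2
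=\sum_{k,l}\|T_k^*v_l\|^2+\sum_{k,l}\big([T_l^*,T_k]v_k,v_l\big)_{L^2}.
\]
For small $h$ the first sum is at least $hC_1$ times itself. The commutator
has principal symbol $(h/i)\{\bar a_l,a_k\}$. Thus Lemma \ref{l:levi} and
G\aa rding's inequality bound the right side below by $(ch/2-Ch^2)\|v\|^2$.
This proves \eqref{e:sub1}. For \eqref{e:sub0}, use
$\|T_kw\|^2=\|T_k^*w\|^2+([T_k^*,T_k]w,w)_{L^2}$ and sum Lemma \ref{l:levi}
over $v=(1,0)$ and $v=(0,1)$.
\end{proof}

Suppose that $W$ is supported in $\bar U$ and $\|W\|_{(1)}<\infty$. Let
$w=Y_0e^{\varphi/h}W$, and let $\chi\in C_c^\infty(U')$ be one near $\bar U$.
Then $w=Y_0\chi Y_0^{-1}w=\chi w+O(h\|w\|)$. Applying \eqref{e:sub0} to
$\chi w$ and using \eqref{e:calc}, we obtain
\begin{equation}\label{e:carl}
\|e^{\varphi/h}W\|_{(h)}\lesssim\|e^{\varphi/h}dW\|_{(h)}.
\end{equation}

\subsection{Removing one cap}

Let ${\cal W}$ be the Hilbert space of distributions $W$ supported in $\bar U$
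with $\|W\|_{(1)}<\infty$.

\begin{lemma}\label{l:cap}
Suppose that $\|f\|_{(1)}<\infty$, that $f$ is supported in ${\cal K}$, and
that $df$ is supported in $\{z=0\}$. For each $j$ there is $W\in{\cal W}$ with
$dW=f$ in $\{\ell_j>3\}$ and $\|W\|_{(1)}\lesssim\|f\|_{(1)}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_j$ and normalize $\|f\|_{(1)}=1$. Let $t$ be a large integer
and $h=1/t$. For $k=0,\dots,t$ put $\Phi_k=t\ell+k\psi$. This is $\varphi/h$
with $\sigma=k/t$. Define
\[
E_k=\min_{W\in{\cal W}}\|e^{\Phi_k}(f-dW)\|_{(h)}.
\]
The minimum is attained, because \eqref{e:carl} shows that $d{\cal W}$ is
closed. We have $\ell+\psi\leq\rho+1/4$ on the support of $f$ and
$\ell+\psi\leq3/2$ on the support of $df$. Hence
\begin{equation}\label{e:start}
E_t\lesssim e^{(\rho+1)t},\qquad\|e^{\Phi_k}df\|_{(h)}\lesssim e^{2t}.
\end{equation}

Fix $k\geq1$, let $W$ be the minimizer, and put $u=Y_1e^{\Phi_k}(f-dW)$, so
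that $\|u\|=E_k$. Choose $\chi\in C_c^\infty(U)$ with $\chi=1$ on
$\{\psi\leq\rho+1\}$. For every $w\in L^2$ the distribution
$e^{-\Phi_k}\chi Y_0^{-1}w$ lies in ${\cal W}$. By minimality, $u$ is
orthogonal to $Y_1d_\varphi\chi Y_0^{-1}w$. The first formula in
\eqref{e:calc} therefore gives
\[
\|T_1^*\chi u_1+T_2^*\chi u_2\|\lesssim hE_k.
\]
Since $d(f-dW)=df$, the second formula and \eqref{e:start} give
\[
\|T_1\chi u_2-T_2\chi u_1\|\lesssim hE_k+h^ne^{2t}.
\]
By \eqref{e:sub1}, $\|\chi u\|\lesssim h^{1/2}E_k+e^{2t}$. Now use the same
$W$ as a competitor for $E_{k-1}$. As
$Y_1e^{-\psi}Y_1^{-1}=e^{-\psi}+O(h)$, we find for large $t$ that
\[
E_{k-1}\leq\|e^{-\psi}u\|+ChE_k
\leq\|\chi u\|+(e^{-\rho-1}+Ch)E_k\leq e^{-\rho}E_k+Ce^{2t}.
\]
Iterating $t$ times and using \eqref{e:start} gives $E_0\lesssim e^{2t}$.

Thus for every integer $t\geq t_0$, with $t_0$ independent of $r$, there is
$W_t\in{\cal W}$ such that
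\begin{equation}\label{e:approx}
\|e^{t\ell}(f-dW_t)\|_{(1)}\lesssim t^Ce^{2t}.
\end{equation}
From \eqref{e:carl} with $\sigma=0$ we obtain $\|W_{t_0}\|_{(1)}\lesssim1$ and
\[
\|e^{t\ell}(W_{t+1}-W_t)\|_{(1)}\lesssim t^{C'}e^{2t}.
\]
Let $\chi_1$ be a smooth function on $\reals$ which is zero on $(-\infty,5/2]$
and one on $[3,\infty)$. Each derivative of $\chi_1(\ell)e^{-t\ell}$ is
bounded on $U'$ by a power of $t$ times $e^{-5t/2}$. Hence $\chi_1(\ell)W_t$
converges in ${\cal W}$ to a limit $W$ with $\|W\|_{(1)}\lesssim1$. By
\eqref{e:approx}, $dW=f$ where $\ell>3$.
\end{proof}

To remove four caps in succession, we must know that each step preserves what
the earlier steps achieved. Unique continuation for one equation is not
available in all directions. The term $\omega\cdot x$ in the weights ensures
that it is always available for one of the two equations.

\begin{lemma}\label{l:ucp}
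Let $r_0$ and $\delta_0$ be small, let $W\in{\cal W}$, and let
$c_i,c_j\in\reals$. Let ${\cal O}$ be one of the sets
\[
\{\ell_j>c_j,\ |x|>1\},\qquad\{\ell_i>c_i,\ \ell_j>c_j\}.
\]
If $dW=0$ in ${\cal O}$, then $W=0$ in ${\cal O}$.
\end{lemma}

\begin{proof}
In ${\cal O}$ we have $P_1W=P_2W=0$. This is an elliptic system in $(x,y)$, so
$W$ is smooth there.

For the first set, fix $x$ with $|x|>1$. If $W(x,\cdot)$ is not identically
zero in $\{\ell_j>c_j\}$, then $\ell_j(x,\cdot)$ attains a maximum on its
support. By (W1) and Lemma \ref{l:dir}(b), the gradient at that point is
simple for $p_1$. This contradicts Theorem \ref{t:Cal}.

For the second set, suppose that $\supp W$ meets ${\cal O}$. The function
$\phi=(\ell_i-c_i)(\ell_j-c_j)$ attains a positive maximum on
${\cal O}\cap\supp W$ at some point $(x_0,y_0)$. There $\nabla_{x,z}\phi$ is a
positive multiple of a vector $(\omega',\kappa')$ as in (W2). In the variables
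$(x,y)$, the gradients $\nabla_y\phi$ and $\nabla_x\phi$ are nonzero multiples
of $\kappa'$ and $\kappa'-r\omega'$.

At least one of these vectors is simple for the corresponding operator.
Otherwise, Lemma \ref{l:dir}(b) gives $a$ and $a'$ with
\[
\kappa'\cdot n_a(p_1(y_0,\cdot))=0,\qquad
(\kappa'-r\omega')\cdot n_{a'}(p_2(x_0,\cdot))=0.
\]
If $a\neq a'$, this contradicts (W2) for small $r_0$ and $\delta_0$. If
$a=a'$, the two unit vectors differ by $O(\delta_0r)$, because of
\eqref{e:near} and $|x_0-y_0|\lesssim r$. Subtracting the equations gives
$\omega'\cdot n_a(p_0)=O(\delta_0)$, which again contradicts (W2).

Suppose that $\nabla_y\phi$ is simple; the other case is the same with $x$ and
$y$ exchanged. Let $\tilde\phi=\phi-|y-y_0|^2$. Choose $\tau>0$ so that the
set $\{|x-x_0|,|y-y_0|\leq\tau\}$ lies in ${\cal O}$ and $\nabla_y\tilde\phi$
is simple on it. This set contains a point $(x',y')$ at which $W\neq0$ and
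$\tilde\phi>\phi(x_0,y_0)-\tau^2$. The maximum of $\tilde\phi(x',\cdot)$ on
$\supp W(x',\cdot)\cap\{|y-y_0|\leq\tau\}$ is then attained where
$|y-y_0|<\tau$. This contradicts Theorem \ref{t:Cal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:shrink}]
We first work at one scale. Suppose that $f$ is supported in
\[
\{|x|\leq1,\ \ell_i\leq c_i\mbox{ for all }i\},\qquad c_i\leq\rho,
\]
and that $df$ is supported in $\{z=0\}$. Fix $j$ and take $W$ from Lemma
\ref{l:cap}. By Lemma \ref{l:ucp}, $W$ vanishes at those points of
$\{\ell_j>3\}$ where $|x|>1$ or $\ell_i>c_i$ for some $i$. Let $\chi_2$ be
smooth, supported in $(3,\infty)$, and one on $[4,\infty)$. Then
$f-d(\chi_2(\ell_j)W)$ satisfies the same hypotheses as $f$, with $c_j$
replaced by $\min(c_j,4)$. Its norm is at most $C\|f\|_{(1)}$.

Do this for $j=1,\dots,4$ and use \eqref{e:sets}. If $f$ is supported in
$\{|x|\leq1,\ |z|\leq2R\}$, we obtain $W$ supported in
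$\{|x|\leq1\}\cap\bar U$ such that
\[
\supp(f-dW)\subset\{|x|\leq1,\ |z|\leq R\},\qquad
\|W\|_{(1)}+\|f-dW\|_{(1)}\leq C\|f\|_{(1)}.
\]

We apply this at the scales $r_k=2^{-k}r_0\geq r$, starting from \eqref{e:fg}
at scale $r_0$. Condition \eqref{e:near} holds at each of these scales. The
support obtained at scale $r_k$ is the one required at scale $r_{k+1}$. The
norms at consecutive scales, regarded as norms of $(g_1,g_2)$, are equivalent
with fixed constants. So the norm after $k$ steps has grown by at most
$C^k\leq(r_0/r)^{\log_2C}$. Up to fixed powers of $r_k$, our norms are
equivalent to $\|g\|_{H^{-s}}$ and $\|W\|_{H^{n-s}}$ in the variables $(x,y)$.
The sum of the distributions $W$ from all the steps has the required
properties.
\end{proof}

\section{From the bilinear form to an equation on the coefficients}
\label{s:maineqn}

We apply Proposition \ref{p:shrink} with $s=s_0+n-2m$, where $s_0=4m+4$. After
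a dilation we may assume that $\bar\Omega\subset B(0,r_0)$. In this section
$L_1$ and $L_2$ are defined on $\reals^3$ and are close to $L_0$ there.

Let $V$ be a differential operator of order at most $2m$ whose coefficients
are distributions supported in $\bar\Omega$. We assume that for smooth $u$ and
$v$,
\[
|\langle Vu,v\rangle|\leq\|V\|\,\|u\|_{H^{2m}(\Omega)}\|v\|_{H^{2m}(\Omega)}
\]
with a finite constant $\|V\|$. The information supplied by the boundary data
will be
\begin{equation}\label{e:orth}
\langle Vu_1,u_2\rangle=0\quad\mbox{whenever $L_1u_1=0$ and $L_2^tu_2=0$ near
$\bar\Omega$.}
\end{equation}

From now on, $O(\tau)$ denotes a distribution, or a differential operator of
bounded order with distributions as coefficients, which is supported in the
closed unit ball and has norm at most $C\tau$ in some space $H^{-s'}$. The
order, $C$ and $s'$ depend only on $L_0$ and $\Omega$. We allow $s'$ to
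increase finitely many times.

\begin{theorem}\label{t:ME}
There are integers $K_1$, $J$ and a number $\theta>0$ with the following
property. Let $L_1$ and $L_2$ be close to $L_0$, and let
$|L_1-L_2|_{K_1}\leq\epsilon$ with $\epsilon>0$ small. If $V$ satisfies
\eqref{e:orth}, then
\begin{equation}\label{e:ME}
V=L_1S-S'L_1+O(\epsilon^\theta\|V\|),
\end{equation}
where $S$ and $S'$ are differential operators of order at most $J$ with
coefficients in $H^{-s_0}$ supported in the closed unit ball.
\end{theorem}

\begin{proof}
We normalize $\|V\|=1$. Let $G_1,G_2:L^2(B)\to H^{2m}(B)$ be right inverses of
$L_1$ and $L_2^t$, and let $\chi\in C_c^\infty(B(0,r_0))$ be one near
$\bar\Omega$. For smooth $u$ and $v$, the functions
\[
u_1=u-G_1\chi L_1u,\qquad u_2=v-G_2\chi L_2^tv
\]
are solutions as in \eqref{e:orth}. Therefore
\[
\langle Vu,v\rangle=\langle Vu_1,G_2\chi L_2^tv\rangle
+\langle VG_1\chi L_1u,v\rangle.
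\]
This says that $V=L_2S-S'L_1$, where
\[
S=\chi G_2^tV(I-G_1\chi L_1),\qquad S'=-VG_1\chi.
\]
These operators define bounded bilinear forms on $H^{2m}\times H^{2m}$. Their
kernels, which we denote by the same letters, are supported in
$\{|x|,|y|\leq r_0\}$. Testing with exponentials shows that the kernels are
bounded in $H^{-s_0}(\reals^6)$.

Let $L_2$ act in $x$ on the first index and let $L_1^t$ act in $y$ on the
second index. The kernel of $V$ is $L_2S-L_1^tS'$, and it is supported in the
diagonal. Put
\[
P_1=(L_1^t)^\sharp L_1^t,\qquad P_2=L_2^\sharp L_2,\qquad
g_1=(L_1^t)^\sharp S,\qquad g_2=L_2^\sharp S'.
\]
Then $P_2g_1-P_1g_2=L_2^\sharp(L_1^t)^\sharp(L_2S-L_1^tS')$ is supported in
the diagonal. We take $\theta=1/(\gamma+2)$ and $r=\epsilon^\theta$. For small
$\epsilon$, condition \eqref{e:near} holds. With $W$ from Proposition
\ref{p:shrink}, set
\[
\tilde S=S-L_1^tW,\qquad\tilde S'=S'-L_2W.
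\]
We still have $V=L_2\tilde S-\tilde S'L_1$ as operators. The new kernels are
compactly supported, vanish for $|x|>1$, and have norms $O(r^{-\gamma})$ in
$H^{-s_0}$.

We claim that they are supported in $\{|x-y|\leq Cr\}$. We know that
$(L_1^t)^\sharp\tilde S=g_1-P_1W$ vanishes for $|x-y|>2Rr$. Pair $\tilde S$ in
$x$ with a test function supported in a ball $B(x_0,r)$. The result is a
compactly supported distribution $v(y)$ with $L_1^t(L_1^t)^\sharp v=0$ outside
$B(x_0,3Rr)$. Each $\kappa_j$ is simple. By Theorem \ref{t:Cal}, the maximum
of $\kappa_j\cdot y$ on $\supp v$ is attained in that ball. By the choice of
$R$, it follows that $\supp v\subset B(x_0,R^2r)$. This proves the claim for
$\tilde S$, and the argument for $\tilde S'$ is the same.

Let $J=\gamma+s_0$. In the formula $\tilde Su(x)=\int\tilde S(x,y)u(y)\,dy$,
replace $u$ by its Taylor polynomial of degree $J$ at $x$. This defines a
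differential operator $S_J$ whose coefficients are $O(r^{-\gamma})$ in
$H^{-s_0}$. After multiplication by a cutoff to $|x-y|\lesssim r$, the Taylor
remainder has norm $O(r^{J+1-s_0})$ in $C^{s_0}$. Hence
\[
\|(\tilde S-S_J)u\|_{H^{-s_0}}\lesssim r\|u\|_{C^{J+1+s_0}(B)}.
\]
Define $S_J'$ in the same way. The operator $V-(L_2S_J-S_J'L_1)$ is a
differential operator of order at most $J+2m$, and it sends each fixed
polynomial to $O(r)$. Applying it to the monomials in order of increasing
degree shows that its coefficients are $O(r)$. Finally, if $K_1$ is large then
$(L_2-L_1)S_J=O(\epsilon r^{-\gamma})=O(r)$. This gives \eqref{e:ME}.
\end{proof}

\section{Uniqueness from the main equation}\label{s:uniq}

\subsection{Lowering the order}

We show next that the operators in \eqref{e:ME} may be taken of first order.

\begin{lemma}\label{l:descent}
Let $L$ be close to $L_0$ and let $0\leq j\leq J$. Suppose that
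$V=LS-S'L+O(\tau)$. Here $S$ and $S'$ have order at most $j$, and their
coefficients lie in a fixed Sobolev space and are supported in the closed unit
ball.
\begin{enumerate}
\item[(a)] If $V$ has order less than $j+2m$, the equation holds with new $S$
and $S'$ whose symbols of degree $j$ are both equal to $c(x,\zeta)I$, with $c$
scalar.
\item[(b)] If $V$ has order less than $j+2m-1$, the equation holds with new
$S$ and $S'$ of order at most $j-1$. If $j=0$, the original $S$ and $S'$ are
$O(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let ${\cal P}_j$ be the space of forms of degree $j$ in $\zeta$. Fix a
complement ${\cal Q}_j$ of $p_0{\cal P}_{j-n}$ in ${\cal P}_j$. Spaces of
forms of negative degree are zero. For $p$ near $p_0$, ${\cal Q}_j$ is also a
complement of $p{\cal P}_{j-n}$, and the projection $\pi_p$ onto it depends
smoothly on $p$.

(a) Let $\sigma$ and $\sigma'$ be the symbols of degree $j$ of $S$ and $S'$.
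The terms of degree $j+2m$ in the equation give
$\Gamma\sigma-\sigma'\Gamma=O(\tau)$. By Lemma \ref{l:end}, the kernel of the
linear map $(\sigma,\sigma')\mapsto\Gamma\sigma-\sigma'\Gamma$ is parametrized
injectively by
\[
(c,w)\mapsto(cI+w\Gamma,\ cI+\Gamma w),
\]
where $c\in{\cal Q}_j$ and $w$ is a matrix of forms of degree $j-2m$. So the
map has constant rank for $\Gamma$ near $\Gamma_0$. On a fixed complement of
its kernel it has a left inverse which depends smoothly on $\Gamma$. It
follows that
\[
\sigma=cI+w\Gamma+O(\tau),\qquad\sigma'=cI+\Gamma w+O(\tau),
\]
with $c(x,\cdot)\in{\cal Q}_j$. Subtract $w(x,D)L$ from $S$ and $Lw(x,D)$ from
$S'$. This does not change $LS-S'L$. Moving the terms $O(\tau)$ into the error
proves (a).

(b) Apply (a), and let $\sigma_-$ and $\sigma_-'$ be the symbols of degree
$j-1$. The lower order coefficients of $L$ commute with the scalar $c$.
Therefore the terms of degree $j+2m-1$ give
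\[
\frac1i\{\Gamma,c\}+\Gamma\sigma_--\sigma_-'\Gamma=O(\tau).
\]
Multiply by $\adj\Gamma$ and take the trace. We obtain
$\frac1i\{p,c\}+p\tr(\sigma_--\sigma_-')=O(\tau)$, and so
\[
\pi_p\big(\nabla_\zeta p\cdot\nabla_xc-\nabla_xp\cdot\nabla_\zeta c\big)=O(\tau).
\]
This is a first order system for the ${\cal Q}_j$-valued distribution $c$. It
is close to the system $c\mapsto\pi_{p_0}(\nabla p_0\cdot\nabla_xc)$. The
symbol of the latter at a real $\xi\neq0$ is multiplication by
$i\xi\cdot\nabla p_0(\zeta)$ modulo $p_0$. This form has degree $n-1$, and it
is nonzero at $\zeta=\xi$. As $p_0$ is irreducible, the symbol is injective.
By \eqref{e:ell}, $c=O(\tau)$, and we move $c(x,D)$ into the error. When $j=0$
there is no $w$, so $S$ and $S'$ are themselves $O(\tau)$.
\end{proof}

Apply part (b) to \eqref{e:ME} for $j=J,\dots,2$, and then part (a) for $j=1$.
Under the hypotheses of Theorem \ref{t:ME} we conclude that
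\begin{equation}\label{e:gauge}
V=L_1(X\cdot D+Z)-(X\cdot D+Z')L_1+O(\tau),\qquad\tau=\epsilon^\theta\|V\|.
\end{equation}
Here $X$ is a vector field and $Z$, $Z'$ are matrices. Their entries lie in a
fixed Sobolev space and are supported in the closed unit ball.

Both proofs below end with the same interpolation. Suppose that
$g\in C^\infty(\bar\Omega)$ satisfies
\begin{equation}\label{e:interp}
\|g\|_{C^K}\lesssim\delta,\qquad
1_\Omega g=O\big(\|g\|_{C^{K_1}}^{1+\theta}\big).
\end{equation}
Let $\alpha=\theta/(1+\theta)$, and take $K$ so large that
$\alpha K-(1-\alpha)s'\geq K_1+2$. Interpolation and Sobolev embedding on
$\Omega$ give
\[
\|g\|_{C^{K_1}}\lesssim\|g\|_{H^{-s'}(\Omega)}^{1-\alpha}\|g\|_{H^K(\Omega)}^\alpha
\lesssim\delta^\alpha\|g\|_{C^{K_1}}.
\]
Thus \eqref{e:interp} implies $g=0$ when $\delta$ is small. We also fix a
linear extension operator from $\bar\Omega$ to $\reals^3$ which is bounded on
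every $C^k$, and we use it to extend $L_j-L_0$ or $C_j-C_0$.

\subsection{Proof of Theorem \ref{t:Elastic}}

Let $L_j=-\mathop{\rm div}C_je(\cdot)$, so that $L_j^t=L_j$. For a bounded
measurable tensor field $H$ on $\Omega$, define $V$ by
\[
\langle Vu,v\rangle=\int_\Omega H(e(u),e(v))\,dx.
\]
Then $V^t=V$ and $\|V\|\lesssim\|H\|_\infty$. We claim that \eqref{e:orth}
implies
\begin{equation}\label{e:H}
1_\Omega H=O(\epsilon^\theta\|H\|_\infty).
\end{equation}

Let $u$ be an infinitesimal rigid motion. Then $Vu=L_1u=0$, so \eqref{e:gauge}
gives $L_1(X\cdot Du+Zu)=O(\tau)$. By \eqref{e:ell}, $X\cdot Du+Zu=O(\tau)$.
Translations give $Z=O(\tau)$, and rotations then give $X=O(\tau)$. Therefore
$V=-Z'L_1+O(\tau)$. Subtracting the transpose of this equation, we find
\[
0=L_1(Z')^t-Z'L_1+O(\tau).
\]
Lemma \ref{l:descent}(b) with $j=0$ gives $Z'=O(\tau)$, and so $V=O(\tau)$.

The principal symbol of $V$ is the quadratic form
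$v\mapsto1_\Omega H(\xi\odot v,\xi\odot v)$, where $\xi\odot v$ is the
symmetrized tensor product. For complex $\xi$ and $v$, the matrices
$\xi\odot v$ fill out the irreducible cubic $\{\det=0\}$, on which no nonzero
quadratic form vanishes. So the components of $1_\Omega H$ are fixed linear
combinations of the leading coefficients of $V$. This proves \eqref{e:H}.

For (a), take $H=C_1-C_2$. If $L_1u_1=L_2u_2=0$, Green's formula gives
\[
\langle Vu_1,u_2\rangle
=\int_{\partial\Omega}(\Lambda_{C_1}-\Lambda_{C_2})u_1\cdot u_2=0.
\]
If $H\neq0$, we may take $\epsilon$ to be a fixed multiple of
$\|H\|_{C^{K_1+1}}$. Then \eqref{e:H} gives \eqref{e:interp}, with $K_1$
increased by one, and this is a contradiction.

For (b), take $C_2=C_1$. The derivative of $\Lambda_C$ in the direction $H$ is
the restriction of the form $\langle Vu,v\rangle$ to solutions. If it
vanishes, then \eqref{e:H} holds for every small $\epsilon>0$. Hence $H=0$.
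\qed

\subsection{Proof of Theorem \ref{t:Main}}

If $F$ and $M$ are as in the theorem, then $u$ and $M(u\circ F)$ have the same
Cauchy data. This proves that the condition is sufficient.

Suppose now that ${\cal C}_{L_1}={\cal C}_{L_2}$. We begin by using a few
solutions to fix the change of variables. If $w^0$ is affine, then
$w=w^0-G_1L_1w^0$ is a real solution of $L_1w=0$ in $B$ which is close to
$w^0$. In this way we obtain an invertible matrix solution $Y$ close to $I$
and solutions $w_k$ close to $x_ke_1$, for $k=1,2,3$. Here $e_1$ is the first
basis vector of $\reals^N$.

For each of these solutions $w$, let $\tilde w$ be a solution for $L_2$ in
$\Omega$ with the same Cauchy data. Then $L_2(\tilde w-w)=(L_1-L_2)w$. For
smooth $v$ with zero Cauchy data, \eqref{e:ell} applies to the extension of
$v$ by zero. Commuting with tangential derivatives and solving the equation
for normal derivatives then gives
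$\|v\|_{H^{k+2m}(\Omega)}\lesssim\|L_2v\|_{H^k(\Omega)}$. Thus $\tilde w$ is
close to $w$ on $\bar\Omega$.

Define maps $\phi$ and $\tilde\phi$ with components
\[
\phi_k=e_1\cdot Y^{-1}w_k,\qquad\tilde\phi_k=e_1\cdot\tilde Y^{-1}\tilde w_k,
\]
and put $F=\phi^{-1}\circ\tilde\phi$ and $M=\tilde Y(Y\circ F)^{-1}$. Both
$F-\mathrm{id}$ and $M-I$ are small and have zero Cauchy data. Extended by the
identity, $F$ is a $C^1$ diffeomorphism of $\reals^3$, so it is a
diffeomorphism of $\bar\Omega$. Define
\[
L_3u=M''\,\big(L_2(M(u\circ F))\big)\circ F^{-1},
\]
where the matrix $M''$ is chosen so that $D_1^{2m}$ has the same coefficient
in $L_3$ as in $L_1$. The operator $L_3$ is close to $L_0$ and has the same
Cauchy data as $L_1$. It suffices to prove that $L_3=L_1$.

We rename $L_3$ as $L_2$ and transform the solutions $\tilde w$ accordingly.
By construction we now have
\begin{equation}\label{e:norm}
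\tilde Y=Y,\qquad e_1\cdot Y^{-1}(\tilde w_k-w_k)=0.
\end{equation}

Let $V=1_\Omega(L_1-L_2)$. If $L_1u_1=0$ and $L_2^tu_2=0$ near $\bar\Omega$,
let $\tilde u_1$ be a solution for $L_2$ with the Cauchy data of $u_1$. Then
\[
\langle Vu_1,u_2\rangle=\int_\Omega L_2(\tilde u_1-u_1)\cdot u_2\,dx=0,
\]
so \eqref{e:orth} holds. Suppose that $L_1\neq L_2$, and let $\epsilon$ be a
fixed multiple of the norm $|L_1-L_2|_{K_1}$ on $\bar\Omega$. Then
$\|V\|\lesssim\epsilon$, and \eqref{e:gauge} holds with
$\tau=\epsilon^{1+\theta}$.

Let $w$ be $Y$ or one of the $w_k$, and put $v=1_\Omega(\tilde w-w)$. Then
$v\in H^{2m}(\reals^3)$ and $L_2v=Vw$. By \eqref{e:ell},
$\|v\|_{H^{2m}}\lesssim\epsilon$, and hence $L_1v=Vw+O(\epsilon^2)$. Applying
\eqref{e:gauge} to $w$ and using \eqref{e:ell} once more, we obtain
\[
X\cdot Dw+Zw=v+O(\tau).
\]
For $w=Y$ we have $v=0$ by \eqref{e:norm}, so $Z=-(X\cdot DY)Y^{-1}+O(\tau)$.
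For $w=w_k$ the equation then reads
\[
X\cdot D(Y^{-1}w_k)=Y^{-1}v+O(\tau).
\]
By \eqref{e:norm}, its first component is $X\cdot D\phi_k=O(\tau)$. As $\phi$
is close to the identity, $X=O(\tau)$, and then $Z=O(\tau)$.

Thus $V=-Z'L_1+O(\tau)$. The coefficient of $D_1^{2m}$ is zero in $V$ and
invertible in $L_1$, so $Z'=O(\tau)$. We have shown that
$1_\Omega(L_1-L_2)=O(\epsilon^{1+\theta})$. This is \eqref{e:interp} for the
coefficients of $L_1-L_2$, which must therefore vanish. This contradiction
completes the proof. \qed

\subsection{Further questions}

The main question left open is whether the smallness assumption can be
removed. Its essential use is in Lemmas \ref{l:levi} and \ref{l:ucp}, where
the variation of the principal symbol must be dominated by the weights on all
of $\Omega$. A global theorem would need a way to localize this argument.

We do not know what happens near a principal part with repeated
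characteristics. In particular, it is open whether Theorem \ref{t:Elastic}
holds in a full neighborhood of an isotropic tensor.

Dimension three is used in Lemma \ref{l:dir}. In higher dimensions the
directions that are not simple can fill an open set, and Lemma \ref{l:ucp}
would have to be replaced.

Finally, we have not tried to estimate $K$. It would be interesting to know
how much regularity these theorems really need, in the spirit of \cite{BFG}.

\appendix

\section{Some algebra of symbols}\label{s:algebra}

\begin{lemma}\label{l:end}
Let $\Gamma$ be an $N\times N$ matrix of forms of degree $2m$ on
$\complexes^3$ such that $p=\det\Gamma$ satisfies (ii). Let $\sigma$ and
$\sigma'$ be matrices of forms of degree $j$. Then
$\Gamma\sigma=\sigma'\Gamma$ if and only if
\[
\sigma=cI+w\Gamma,\qquad\sigma'=cI+\Gamma w
\]
for a form $c$ of degree $j$ and a matrix $w$ of forms of degree $j-2m$. The
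form $c$ is determined modulo $p$ and may be any representative of its class.
Once $c$ is chosen, $w$ is determined.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. Suppose that
$\Gamma\sigma=\sigma'\Gamma$. Since
$\partial_kp=\tr(\adj\Gamma\,\partial_k\Gamma)$, condition (ii) shows that
$\adj\Gamma\neq0$ on the curve $\{p=0\}$. There the kernel of $\Gamma$ is the
line spanned by the columns of $\adj\Gamma$. The matrix $\sigma$ preserves
this line, so $\sigma\adj\Gamma=c\adj\Gamma$ on the curve. Locally $c$ is a
quotient of forms with nonvanishing denominator, so it is a section of
${\cal O}(j)$ on the curve. Such a section is the restriction of a form,
because $H^1({\bf P}^2,{\cal O}(j-n))=0$ \cite[Theorem III.5.1]{Ha}.

For any such form $c$, the entries of $(\sigma-cI)\adj\Gamma$ vanish on the
curve. Since $p$ is irreducible, $(\sigma-cI)\adj\Gamma=pw$ for some $w$.
Multiplying by $\Gamma$ gives $\sigma=cI+w\Gamma$. Then
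$\sigma'\Gamma=(cI+\Gamma w)\Gamma$ gives the formula for $\sigma'$. The last
assertions hold because $c$ is the eigenvalue of $\sigma$ on $\ker\Gamma$ and
$\Gamma$ is invertible off the curve.
\end{proof}

\begin{lemma}\label{l:generic}
Conditions (ii) and (iii) hold outside a proper algebraic subset of each of
the following spaces:
\begin{enumerate}
\item[(a)] the $N\times N$ matrices of forms of degree $2m$,
\item[(b)] any linear space of elasticity tensors which contains the tensors
with cubic symmetry about the coordinate axes.
\end{enumerate}
\end{lemma}

\begin{proof}
We allow complex coefficients, and we strengthen (iii) by allowing complex
lines in ${\bf P}^2$ and complex divisors. The set where (ii) fails and the
set where (iii) fails are then algebraic, since each is the image of an
algebraic set under a proper projection. It suffices to find, for each
condition separately, one complex symbol that satisfies it. A proper complex
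algebraic subset meets the real points in a proper algebraic subset.

(a) For $\zeta\neq0$, evaluation $\Gamma\mapsto\Gamma(\zeta)$ is onto the
space of matrices. By Sard's theorem, a generic $\Gamma$ is transverse to the
manifolds of matrices of each fixed rank. Matrices of corank at least two have
codimension four and are missed. Along the matrices of corank one,
transversality is (ii).

For (iii), take $\Gamma$ diagonal and fix a line. The nonzero binary forms of
degree $n$ that are divisible by the cube of a quadratic or the square of a
quartic have codimension four, or there are none. Up to scalars, a binary form
has finitely many factorizations. The vanishing of one diagonal entry on the
line imposes $2m+1\geq3$ conditions. So (iii) fails on this line only in
codimension at least three. Lines form a two-dimensional family, so a generic
diagonal $\Gamma$ satisfies (iii).

(b) The symbols of cubic tensors include
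\[
\Gamma(\zeta)=(\zeta\cdot\zeta)I+b\,\zeta\zeta^t
+k\mathop{\rm diag}(\zeta_1^2,\zeta_2^2,\zeta_3^2),\qquad b,k\in\complexes.
\]
If $\sigma_1,\sigma_2,\sigma_3$ are the elementary symmetric functions of the
$\zeta_i^2$, then
\[
p=(1+k+b)\sigma_1^3+(k^2+2bk)\sigma_1\sigma_2+(k^3+3bk^2)\sigma_3.
\]
Let $k$ be a root of $k^3+6(k+1)^2=0$, and let $b=-k(k+1)/(3k+2)$. Then $p$ is
a nonzero multiple of
$\sigma_1^3-3\sigma_1\sigma_2+3\sigma_3=\zeta_1^6+\zeta_2^6+\zeta_3^6$, which
satisfies (ii).

For (iii), take $b=0$ and $k=1$. Then $p=q_1q_2q_3$, where
$q_i=\zeta\cdot\zeta+\zeta_i^2$ defines a nonsingular conic. The three conics
have no common point. Since $n=6$, condition (iii) can fail only if $p$ is the
cube of a quadratic form on some line. After a permutation of the indices,
this line is tangent to $\{q_1=0\}$ and to $\{q_3=0\}$, and $q_2$ vanishes at
both points of contact. At a common zero of $q_1$ and $q_2$ we may take
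$(\zeta_1^2,\zeta_2^2,\zeta_3^2)=(1,1,-3)$. The tangent to $\{q_1=0\}$ there
has coefficients $a=(2\zeta_1,\zeta_2,\zeta_3)$. It is tangent to $\{q_3=0\}$
only if $a_1^2+a_2^2+a_3^2/2=0$, but this sum equals $7/2$.
\end{proof}

\end{document}
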